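\documentclass[reqno,10pt]{article}
\usepackage[hmargin=1in,vmargin=1.25in,a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\er}{\mathrm{e}}
\newcommand{\Lcl}{L^{\mathrm{cl}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bS}{\mathbf{S}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The Lieb--Thirring conjecture for radial potentials\\ in dimensions five and higher%
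\footnote{\textbf{MSC(2020):} Primary 35P15. Secondary 35J10, 81Q10, 11P21. \textbf{Keywords:} Schr\"odinger operator, eigenvalues, Lieb--Thirring inequality, semiclassical constant, lattice sums, Hardy inequality.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lieb--Thirring conjecture on the sum of negative eigenvalues for all radial potentials in every dimension $d\ge5$ and, more generally, for all potentials invariant under the rotations of a five-dimensional subspace. In this class the semiclassical constant is therefore valid precisely for Riesz means of order at least one. The proof combines separation of variables, sharp bounds for lattice sums of convex functions, and one-dimensional estimates along rays in a plane of two spectral parameters. As by-products, we show that in high dimensions the semiclassical constant survives the subtraction of asymptotically one third of the Hardy potential, and no more, and that for radial potentials in $\R^3$ the conjectured bound holds for the sum over all states of non-zero angular momentum.
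\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}\label{sec:intro}

\subsection{Preliminaries}
Let $V\ge0$ be a function on $\R^d$ which decays at infinity, and let $E_1\le E_2\le\dots<0$ be the negative eigenvalues of the Schr\"odinger operator $-\Delta-V$. We write $x_\pm:=\max\{\pm x,0\}$ and consider the Riesz means
\[
\Tr(-\Delta-V)_-^\gamma=\sum_j|E_j|^\gamma .
\]
Their behaviour at strong coupling is described by Weyl's law,
\begin{equation}\label{eq:Weyl}
\lim_{\alpha\to+\infty}\alpha^{-\gamma-\frac d2}\Tr(-\Delta-\alpha V)_-^\gamma=\Lcl_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}\,\dr x,
\qquad
\Lcl_{\gamma,d}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma\left(\gamma+1+\frac d2\right)}.
\end{equation}

Fifty years ago, Lieb and Thirring \cite{LT} conjectured that for $d\ge3$ and $\gamma=1$ the Weyl term bounds the Riesz mean at every coupling:
\begin{equation}\label{eq:LT}
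\Tr(-\Delta-V)_-^\gamma\le\Lcl_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}\,\dr x .
\end{equation}
This is the counterpart of P\'olya's conjecture for Schr\"odinger operators. It says that the Thomas--Fermi functional is a lower bound for the kinetic energy of fermions.

Inequality \eqref{eq:LT} is known for $\gamma\ge\frac32$, by \cite{LT,AL} for $d=1$ and by Laptev and Weidl \cite{LW} for all $d$. Helffer and Robert \cite{HR} showed that it fails for $\gamma<1$ in every dimension. For $\gamma=1$ and general $V$ it has been proved with an extra factor, for instance $1.456$ in \cite{FHJN}. That factor has since been lowered but, to our knowledge, not to one. The exact inequality with $\gamma=1$ is known for special potentials, among them infinitely deep wells \cite{Ber,LY}, harmonic oscillators \cite{dlB,Lap}, and the shifted Coulomb potential \cite{CWZ}. We refer to \cite{Fr} for a survey.

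\subsection{Main result}
Let $2\le n\le d$, and write the points of $\R^d$ as $x=(y,z)$ with $y\in\R^n$ and $z\in\R^{d-n}$. We call a potential \emph{$n$-radial} if it depends only on $|y|$ and $z$. For $n=d$ these are the usual radial potentials. No condition is imposed on the dependence on $|y|$ and $z$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge5$ and $\gamma\ge1$. Then inequality \eqref{eq:LT} holds for every non-negative $5$-radial potential $V\in L^{\gamma+d/2}(\R^d)$. In particular, the Lieb--Thirring conjecture holds for all radial potentials in every dimension $d\ge5$.
\end{theorem}

The constant is optimal by \eqref{eq:Weyl}. The range of $\gamma$ is optimal as well, since the counterexample of \cite{HR} is the isotropic harmonic oscillator, which is radial.

The dual form of Theorem \ref{thm:main} applies to functions with no symmetry at all.

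\begin{corollary}\label{cor:kinetic}
Let $d\ge5$, and let $u_1,\dots,u_N\in H^1(\R^d)$ be orthonormal in $L^2(\R^d)$. Let $\overline\rho$ be the average of $\rho:=\sum_j|u_j|^2$ over the rotations of the first five coordinates. Then
\[
\sum_{j=1}^N\int_{\R^d}|\nabla u_j|^2\,\dr x\ge\frac{d}{d+2}\,\frac{4\pi^2}{\omega_d^{2/d}}\int_{\R^d}\overline\rho^{\,1+\frac2d}\,\dr x,
\]
where $\omega_d$ is the volume of the unit ball in $\R^d$.
\end{corollary}

\begin{remark}
The closest earlier work known to us is that of Glaser, Grosse and Martin \cite{GGM}. Using the variable $\log|x|$, they related the number of bound states of a radial potential in $\R^d$ to a Riesz mean of order $\frac{d-1}{2}$ of a one-dimensional operator. We use their device in Lemma \ref{lem:horizontal}. Applied energy by energy, it gives \eqref{eq:LT} only up to a factor greater than one. This is unavoidable, because \eqref{eq:LT} is false for $\gamma=0$.
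\end{remark}

\begin{remark}
We do not prove the conjecture for potentials without symmetry, nor for radial potentials in dimensions three and four. Theorems \ref{thm:Hardy} and \ref{thm:low} below are the best we obtain in those two dimensions.
\end{remark}

\subsection{Ideas of the proof}\label{sec:ideas}
Our argument resembles in outline the strategy used by Filonov, Levitin, Polterovich and Sher to prove P\'olya's conjecture for balls \cite{FLPS-balls} and annuli \cite{FLPS}. They separate variables, so that the spectral quantity becomes a sum over the lattice of angular momenta. They then compare this sum with the integral which gives the Weyl term, using convexity or concavity of the summand. Where one comparison loses a lower-order term, they recover it from a gain in another.

In their setting the summand is controlled by Bessel phase functions. An arbitrary potential offers nothing so explicit, and we proceed in three steps.

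First, we observe that for $\gamma=1$ the required convexity is automatic. The contribution of one spherical harmonic to $\sum_j|E_j|$ is a convex function $F$ of the \emph{square} of the angular momentum, see Lemma \ref{lem:convex}.

Second, we bound lattice sums of convex functions. Set
\[
\nu_\ell:=\ell+\frac{n-2}{2},\qquad m_0:=1,\qquad m_\ell:=\frac{(2\ell+n-2)\,(\ell+n-3)!}{\ell!\,(n-2)!}\quad(\ell\ge1),
\]
so that $m_\ell$ is the dimension of the space of spherical harmonics of degree $\ell$ on $\mathbb S^{n-1}$. The following sums play the role of the trapezoidal floor sums of \cite{FLPS}.

\begin{definition}
For a function $F:(0,\infty)\to[0,\infty)$ and $c<\nu_0^2$, the \emph{angular lattice sums} of $F$ are
\[
\bS_n(F,c):=\sum_{\ell=0}^\infty m_\ell\,F\left(\nu_\ell^2-c\right),\qquad
\bS_n^\perp(F):=\sum_{\ell=1}^\infty m_\ell\,F\left(\nu_\ell^2\right).
\]
\end{definition}

\begin{theorem}\label{thm:lattice}
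Let $F:(0,\infty)\to[0,\infty)$ be convex and vanish for large arguments, and let
\[
b_n:=\frac{n^2-7n+9}{12}.
\]
Then
\begin{align}
\bS_n(F,b_n)&\le\frac{1}{(n-2)!}\int_0^\infty F(s)\,s^{\frac{n-3}2}\,\dr s&&\text{for }n\ge2,\label{eq:lat1}\\
\bS_5(F,0)&\le\frac16\int_{1/4}^\infty F(s)\left(s+\tfrac18\right)\dr s,\label{eq:lat2}\\
\bS_n^\perp(F)&\le\int_{1/4}^\infty F(s)\left(s-\tfrac14\right)^{\frac{n-3}2}\dr s&&\text{for }n=2,3.\label{eq:lat3}
\end{align}
\end{theorem}

Third, we estimate the integrals on the right. Each of them is an integral of a one-dimensional counting function $\cN(s,E)$ over a quadrant, where $s$ is the squared angular momentum and $-E$ is the energy. We foliate the quadrant by rays. On each ray the integral is a Riesz mean of order at least $\frac32$, for which the semiclassical constant is available.

For $n\ge6$ we have $b_n>0$, and rays parallel to the $s$-axis suffice. For $n=5$ we have $b_5=-\frac1{12}$, so the lattice sum can exceed the corresponding integral. We then use a fan of rays issuing from the corner of the quadrant. The Liouville transformation along these rays creates an additional potential. It is repulsive on average, and it pays for the excess.

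The same three steps allow an inverse-square term. Hardy-type versions of \eqref{eq:LT} with larger constants go back to Ekholm and Frank \cite{EF}. We keep the semiclassical constant.

\begin{theorem}\label{thm:Hardy}
Let $2\le n\le d$, $\gamma\ge1$, and
\[
c_2:=-\tfrac13,\qquad c_3:=-\tfrac12,\qquad c_4:=-\tfrac14,\qquad c_5:=0,\qquad c_n:=\frac{n^2-7n+9}{12}\quad\text{for }n\ge6.
\]
Then every non-negative $n$-radial $V\in L^{\gamma+d/2}(\R^d)$ satisfies
\begin{equation}\label{eq:Hardy}
\Tr\left(-\Delta-\frac{c_n}{|y|^2}-V\right)_-^\gamma\le\Lcl_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}\,\dr x .
\end{equation}
\end{theorem}

Theorem \ref{thm:main} is the case $n=5$. As $n\to\infty$, the number $c_n$ is asymptotically one third of the Hardy constant $\frac{(n-2)^2}4$. Proposition \ref{prop:sharp} shows that this fraction cannot be increased.

For $n=2,3$ we can also remove the inverse-square term, at the price of discarding a single angular sector. If $V$ is $n$-radial, let $(-\Delta-V)^\perp$ be the restriction of $-\Delta-V$ to the orthogonal complement of the $n$-radial functions.

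\begin{theorem}\label{thm:low}
Let $n\in\{2,3\}$, $d\ge n$ and $\gamma\ge1$. Then every non-negative $n$-radial $V\in L^{\gamma+d/2}(\R^d)$ satisfies
\[
\Tr\left((-\Delta-V)^\perp\right)_-^\gamma\le\Lcl_{\gamma,d}\int_{\R^d}V^{\gamma+\frac d2}\,\dr x .
\]
\end{theorem}

Thus, for a radial potential in $\R^3$, the sum $\sum_j|E_j|$ can exceed the conjectured bound by at most the contribution of the $s$-states.

\subsection{Plan of the paper}
In \S\ref{sec:reduction} we separate variables and reduce the problem to a bound on an angular lattice sum. Theorem \ref{thm:lattice} is proved in \S\ref{sec:sums}. In \S\ref{sec:rays} we estimate the counting function along the two families of rays. These ingredients are combined in \S\ref{sec:proofs}. In \S\ref{sec:sharp} we show that the constants $c_n$ are asymptotically optimal.

\section{Separation of variables and reduction to a lattice sum}\label{sec:reduction}

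We rely on the following result, see \cite[Theorem 3.1]{LW}.

\begin{theorem}[Laptev--Weidl]\label{thm:LW}
Let $\cG$ be a separable Hilbert space, $k\ge1$ and $\gamma\ge\frac32$. Let $P$ be a measurable function on $\R^k$ whose values are non-negative compact operators on $\cG$, with $\Tr P^{\gamma+k/2}\in L^1(\R^k)$. Then the operator $-\Delta-P$ in $L^2(\R^k;\cG)$ satisfies
\[
\Tr(-\Delta-P)_-^\gamma\le\Lcl_{\gamma,k}\int_{\R^k}\Tr P(x)^{\gamma+\frac k2}\,\dr x .
\]
\end{theorem}

For $c<\nu_0^2=\frac{(n-2)^2}4$, we define $H_c:=-\Delta-c|y|^{-2}-V$ by closing its quadratic form on $C_0^\infty(\{y\ne0\})$. The form is bounded below by the Hardy and Sobolev inequalities. For $c=0$ and any $n\ge2$ the same definition gives the usual operator, since $C_0^\infty(\{y\neq0\})$ is dense in $H^1(\R^d)$. We repeatedly use the variational formula
\begin{equation}\label{eq:KyFan}
\Tr H_-=\sup\Bigl\{-\sum_jq[u_j]\Bigr\},
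\end{equation}
in which $q$ is the form of a semibounded operator $H$ and $(u_j)$ runs over the finite orthonormal families in a form core.

We start with two standard reductions, which apply to both Theorems \ref{thm:Hardy} and \ref{thm:low}.

It suffices to treat $\gamma=1$, by the argument of Aizenman and Lieb \cite{AL}. Indeed, for $\gamma>1$,
\[
\Tr H_-^\gamma=\gamma(\gamma-1)\int_0^\infty\tau^{\gamma-2}\,\Tr(H+\tau)_-\,\dr\tau .
\]
The potentials $(V-\tau)_+$ are $n$-radial and belong to $L^{1+d/2}$. Applying the case $\gamma=1$ to them and integrating in $\tau$ produces the constant $\Lcl_{\gamma,d}$.

For $\gamma=1$, we may assume that $V$ is continuous and has compact support in $\{y\ne0\}$. Indeed, such potentials are dense among the non-negative $n$-radial elements of $L^{1+d/2}$, and for a fixed family of test functions the sum in \eqref{eq:KyFan} is continuous in $V\in L^{1+d/2}$. We make this assumption until the end of the proofs of Theorems \ref{thm:Hardy} and \ref{thm:low}.

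Next we remove the variable $z$, as in \cite{LW}. If $d=n$, set $\cG:=\mathbb C$ and $W(r):=V(r)$. If $d>n$, set
\[
\cG:=L^2(\R^{d-n}),\qquad W(r):=\bigl(-\Delta_z-V(r,\cdot)\bigr)_- .
\]
In both cases $W\ge0$ is norm continuous, has compact support in $(0,\infty)$, and has uniformly bounded finite rank. Moreover,
\begin{equation}\label{eq:lift}
H_c\ge-\Delta_y-\frac{c}{|y|^2}-W(|y|)\qquad\text{in }L^2(\R^n;\cG).
\end{equation}
Since $1+\frac n2\ge\frac32$ and $\Lcl_{1,n}\Lcl_{1+n/2,\,d-n}=\Lcl_{1,d}$, Theorem \ref{thm:LW} gives
\begin{equation}\label{eq:Weylterm}
\mathcal W:=\Lcl_{1,n}\int_{\R^n}\Tr W(|y|)^{1+\frac n2}\,\dr y\le\Lcl_{1,d}\int_{\R^d}V^{1+\frac d2}\,\dr x .
\end{equation}

We now pass to the cylinder $\R\times\mathbb S^{n-1}$ by setting $|y|=\er^t$. Let
\[
U(t):=\er^{2t}W(\er^t).
\]
For $s>0$, $E\ge0$ and $\phi\in C_0^\infty(\R;\cG)$, put
\begin{equation}\label{eq:Q}
Q_{s,E}[\phi]:=\int_\R\Bigl(\|\phi'\|^2+\left(s+E\er^{2t}\right)\|\phi\|^2-\langle U\phi,\phi\rangle\Bigr)\,\dr t .
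\end{equation}
Let $\cN(s,E)$ be the maximal dimension of a subspace on which $Q_{s,E}$ is negative definite. This function is non-increasing in both variables. It is finite by Theorem \ref{thm:LW}, and it vanishes if $s\ge\sup\|U\|$ or $E\ge\sup\|W\|$. Define
\begin{equation}\label{eq:F}
F(s):=\int_0^\infty\cN(s,E)\,\dr E,\qquad s>0 .
\end{equation}

\begin{lemma}\label{lem:convex}
The function $F$ is finite, non-negative and convex, and it vanishes for large $s$. Moreover,
\[
\Tr(H_c)_-\le\bS_n(F,c)\quad\text{for }c<\nu_0^2,\qquad\text{and}\qquad\Tr\left(H_0^\perp\right)_-\le\bS_n^\perp(F).
\]
\end{lemma}

\begin{proof}
Let $h_s$ be the operator in $L^2(\R,\er^{2t}\dr t;\cG)$ generated by the form $Q_{s,0}$. Then $\cN(s,E)$ is the number of eigenvalues of $h_s$ below $-E$, so that $F(s)=\Tr(h_s)_-$. Neither the Hilbert space nor the form core depends on $s$, and $Q_{s,0}[\phi]$ is affine in $s$. Hence \eqref{eq:KyFan} exhibits $F$ as a supremum of affine functions, and $F$ is convex. The other properties of $F$ follow from those of $\cN$.

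Let $Y$ be a normalised spherical harmonic of degree $\ell$, and let $u(y)=|y|^{-\frac{n-2}2}\phi(\log|y|)\,Y(y/|y|)$. Then
\[
\int_{\R^n}\|u\|^2\,\dr y=\int_\R\er^{2t}\|\phi\|^2\,\dr t,\qquad
\int_{\R^n}\left(\|\nabla u\|^2-\frac{c}{|y|^2}\|u\|^2-\langle Wu,u\rangle\right)\dr y=Q_{\nu_\ell^2-c,\,0}[\phi].
\]
The right-hand side of \eqref{eq:lift} is therefore the orthogonal sum over $\ell\ge0$ of $m_\ell$ copies of $h_{\nu_\ell^2-c}$. Both sides of \eqref{eq:lift} respect the decomposition into spherical harmonics, and the $n$-radial functions form the sector $\ell=0$. Both inequalities now follow from \eqref{eq:KyFan}.
\end{proof}

\section{Angular lattice sums of convex functions}\label{sec:sums}

A function $F$ as in Theorem \ref{thm:lattice} can be written as
\[
F(s)=\int_{(0,\infty)}(\tau-s)_+\,\dr\varrho(\tau),\qquad s>0,
\]
with the non-negative measure $\varrho=F''$. All three inequalities of the theorem are linear in $F$. By Tonelli's theorem, it suffices to prove them for $F(s)=(\tau-s)_+$ with $\tau>0$.

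We begin with a bound on the Riesz mean of the sphere. It is known, see Buoso, Luzzini, Provenzano and Stubbe \cite{BLPS}, and we include a short proof for completeness.

\begin{lemma}\label{lem:sphere}
For all $n\ge2$ and $\tau\in\R$,
\[
R_n(\tau):=\sum_{\ell=0}^\infty m_\ell\left(\tau-\nu_\ell^2\right)_+\le\frac{4}{(n+1)\,(n-1)!}\,(\tau-b_n)_+^{\frac{n+1}2}.
\]
\end{lemma}

\begin{proof}
It is enough to bound $\sum_{\ell\le L}m_\ell(\tau-\nu_\ell^2)$ for each $L\ge0$. We have
\begin{equation}\label{eq:sums}
N_L:=\sum_{\ell\le L}m_\ell=\frac{(2L+n-1)\,(L+n-2)!}{L!\,(n-1)!},\qquad
\sum_{\ell\le L}m_\ell\,\ell(\ell+n-2)=\frac{n-1}{n+1}\,L(L+n-1)\,N_L .
\end{equation}
Both identities follow by induction on $L$. For the second one, the induction step reduces to
\[
(L+n-1)(2L+n-1)-(L-1)(2L+n-3)=(n+1)(2L+n-2).
\]

Set
\[
\sigma:=L+\frac{n-1}2,\qquad X:=\sigma^2-\frac{(n-2)(n-3)}{12}.
\]
Then $N_L=\frac{2}{(n-1)!}\,\sigma\prod_j(\sigma+j)$, where $j$ takes the $n-2$ values $-\frac{n-3}2,-\frac{n-5}2,\dots,\frac{n-3}2$. The square of $\sigma\prod_j(\sigma+j)$ is the product of the $n-1$ positive numbers $\sigma^2$ and $\sigma^2-j^2$. Their arithmetic mean is $X$, because $\sum_jj^2=\frac{(n-1)(n-2)(n-3)}{12}$. The inequality between the arithmetic and geometric means gives
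\[
N_L\le\frac{2}{(n-1)!}\,X^{\frac{n-1}2}.
\]
Next, $\nu_\ell^2=\ell(\ell+n-2)+\frac{(n-2)^2}4$ and $L(L+n-1)=\sigma^2-\frac{(n-1)^2}4$. Hence \eqref{eq:sums} yields
\[
\frac1{N_L}\sum_{\ell\le L}m_\ell\,\nu_\ell^2
=\frac{n-1}{n+1}X+\frac{(n-2)^2}4-\frac{(n-1)(2n-3)}{12}
=\frac{n-1}{n+1}X+b_n .
\]
Therefore
\[
\sum_{\ell\le L}m_\ell\left(\tau-\nu_\ell^2\right)\le\frac{2}{(n-1)!}\,X^{\frac{n-1}2}\left(\tau-b_n-\frac{n-1}{n+1}X\right)_+ .
\]
As a function of $X\ge0$, the right-hand side is largest at $X=(\tau-b_n)_+$, where it equals the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $F(s)=(\tau-s)_+$. Note that $\nu_0^2-b_n=\frac{(n-1)(2n-3)}{12}>0$, so the left-hand side of \eqref{eq:lat1} is defined. It equals $R_n(\tau+b_n)$, and the right-hand side equals $\frac{4}{(n+1)(n-1)!}\tau^{\frac{n+1}2}$. Thus \eqref{eq:lat1} is Lemma \ref{lem:sphere}.

For the other two bounds, put $S:=\tau-\frac14$. We may assume that $S>0$, since otherwise both sides vanish.

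Inequality \eqref{eq:lat2} reads
\begin{equation}\label{eq:five}
36\,R_5(\tau)\le S^3+\tfrac98S^2 .
\end{equation}
For $n=5$ we have $\nu_0^2=\frac94$ and $\nu_1^2=\frac{25}4$. We consider three cases.

\textbf{Case 1:} $S\le2$. Here $R_5(\tau)=0$.

\textbf{Case 2:} $2\le S\le3$. Here $R_5(\tau)=S-2$. The function $S^3+\frac98S^2-36(S-2)$ has derivative $3S^2+\frac94S-36<0$ on $[2,3]$, and its value at $S=3$ is $\frac98>0$.

\textbf{Case 3:} $S\ge3$. Lemma \ref{lem:sphere} with $b_5=-\frac1{12}$ gives
\[
36\,R_5(\tau)\le\left(S+\tfrac13\right)^3=S^3+S^2+\tfrac13S+\tfrac1{27},
\]
and $\frac13S+\frac1{27}\le\left(\frac19+\frac1{243}\right)S^2\le\frac18S^2$. This completes the proof of \eqref{eq:five}.

It remains to prove \eqref{eq:lat3}. Let $L\ge1$. If $n=3$, then \eqref{eq:sums} gives, with $M:=L(L+2)$,
\[
\sum_{\ell=1}^Lm_\ell\left(\tau-\nu_\ell^2\right)=MS-\frac{M(M+1)}2\le\frac{S^2}2 .
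\]
If $n=2$, then
\[
\sum_{\ell=1}^Lm_\ell\left(\tau-\nu_\ell^2\right)=2L\left(\tau-\frac{L^2}3-\frac L2-\frac16\right)\le2L\left(S-\frac{L^2}3\right)\le\frac43S^{\frac32}.
\]
In each case the last expression is the right-hand side of \eqref{eq:lat3}.
\end{proof}

\section{Bounds on the counting function along rays}\label{sec:rays}

From now on $F$ is the function \eqref{eq:F}. For $a>-1$, set
\[
K_a:=\frac{\Gamma(a+1)}{2\sqrt\pi\,\Gamma\left(a+\frac72\right)},
\]
so that
\begin{equation}\label{eq:Ka}
\frac{\Lcl_{a+1,1}}{(a+1)\left(a+\frac52\right)}=K_a,\qquad\frac{\Lcl_{a+2,1}}{a+2}=(a+1)K_a,\qquad K_0=\frac72K_1 .
\end{equation}
The duplication formula for the gamma function gives
\[
\frac{K_{(n-3)/2}}{(n-2)!}=\frac{2^{1-n}}{\Gamma\left(\frac n2\right)\Gamma\left(2+\frac n2\right)}=\Lcl_{1,n}\left|\mathbb S^{n-1}\right| .
\]
The Weyl term defined in \eqref{eq:Weylterm} can therefore be written as
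\begin{equation}\label{eq:WviaU}
\mathcal W=\frac{K_a}{(n-2)!}\int_\R\Tr U(t)^{a+\frac52}\,\er^{-2t}\,\dr t\qquad\text{with }a=\frac{n-3}2 .
\end{equation}

\subsection{Parallel rays}
The first estimate is the argument of \cite{GGM}, integrated over the energy.

\begin{lemma}\label{lem:horizontal}
If $a\ge\frac12$, then
\[
\int_0^\infty F(s)\,s^a\,\dr s\le K_a\int_\R\Tr U(t)^{a+\frac52}\,\er^{-2t}\,\dr t .
\]
\end{lemma}

\begin{proof}
Fix $E>0$. By \eqref{eq:Q}, $\cN(s,E)$ is at most the number of eigenvalues below $-s$ of the operator $-\frac{\dr^2}{\dr t^2}-(U-E\er^{2t})_+$ in $L^2(\R;\cG)$. Theorem \ref{thm:LW} with $k=1$ and $\gamma=a+1\ge\frac32$ gives
\[
\int_0^\infty\cN(s,E)\,s^a\,\dr s\le\frac{\Lcl_{a+1,1}}{a+1}\int_\R\Tr\left(U(t)-E\er^{2t}\right)_+^{a+\frac32}\dr t .
\]
Now integrate in $E$ and use \eqref{eq:Ka}.
\end{proof}

\subsection{A fan of rays}
Define
\begin{equation}\label{eq:p}
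p(\eta):=\frac14+\eta-\frac54\eta^2=\frac{(1-\eta)(1+5\eta)}4=\frac9{20}-\frac54\left(\eta-\frac25\right)^2,\qquad\eta\in[0,1],
\end{equation}
and
\[
\Psi_a(u):=(a+1)\int_0^1(1-\eta)^a\bigl(u-p(\eta)\bigr)_+^{a+\frac52}\,\dr\eta,\qquad u\ge0 .
\]
Since $p\ge0$ on $[0,1]$, we have
\begin{equation}\label{eq:Psitrivial}
0\le\Psi_a(u)\le u^{a+\frac52}.
\end{equation}

\begin{lemma}\label{lem:fan}
If $a\ge-\frac12$, then
\[
\int_{1/4}^\infty F(s)\left(s-\tfrac14\right)^a\dr s\le K_a\int_\R\Tr\Psi_a\bigl(U(t)\bigr)\,\er^{-2t}\,\dr t .
\]
\end{lemma}

\begin{proof}
Parametrise the quadrant $\{s>\frac14,\ E>0\}$ by $s=\frac14+\lambda$ and $E=\beta\lambda$, with $\lambda,\beta>0$. Then $\dr s\,\dr E=\lambda\,\dr\lambda\,\dr\beta$, and the left-hand side equals
\begin{equation}\label{eq:fan}
\int_0^\infty\int_0^\infty\cN\left(\tfrac14+\lambda,\beta\lambda\right)\lambda^{a+1}\,\dr\lambda\,\dr\beta .
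\end{equation}

Fix $\beta$, and put
\[
w(t):=1+\beta\er^{2t},\qquad\eta(t):=\frac{\beta\er^{2t}}{w(t)}\in(0,1).
\]
Then $w'=2\eta w$ and $w''=4\eta w$. We make the Liouville transformation
\[
\xi:=\int_0^t\sqrt{w(t')}\,\dr t',\qquad\phi(t)=g(t)\,\psi(\xi),\qquad g:=w^{-1/4}.
\]
The map $t\mapsto\xi$ is a diffeomorphism of $\R$, so $\phi\mapsto\psi$ is a linear bijection of $C_0^\infty(\R;\cG)$. We have $w\|\phi\|^2\,\dr t=\|\psi\|^2\,\dr\xi$, and an integration by parts gives
\[
\int_\R\|\phi'\|^2\,\dr t=\int_\R\|\psi'\|^2\,\dr\xi-\int_\R\frac{g''}{g}\,\|\phi\|^2\,\dr t,
\qquad
-\frac{g''}g=\frac{w''}{4w}-\frac{5\,(w')^2}{16\,w^2}=\eta-\frac54\eta^2 .
\]
Consequently,
\[
Q_{\frac14+\lambda,\,\beta\lambda}[\phi]=\int_\R\left(\|\psi'\|^2+\lambda\|\psi\|^2-\frac1w\bigl\langle\bigl(U-p(\eta)\bigr)\psi,\psi\bigr\rangle\right)\dr\xi .
\]
Thus $\cN(\frac14+\lambda,\beta\lambda)$ is at most the number of eigenvalues below $-\lambda$ of
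\[
-\frac{\dr^2}{\dr\xi^2}-\frac1w\bigl(U-p(\eta)\bigr)_+ .
\]
Because $p\ge0$, this potential has finite rank and compact support. Theorem \ref{thm:LW} with $k=1$ and $\gamma=a+2\ge\frac32$, together with $\dr\xi=\sqrt w\,\dr t$, yields
\[
\int_0^\infty\cN\left(\tfrac14+\lambda,\beta\lambda\right)\lambda^{a+1}\,\dr\lambda\le\frac{\Lcl_{a+2,1}}{a+2}\int_\R w^{-a-2}\,\Tr\bigl(U-p(\eta)\bigr)_+^{a+\frac52}\,\dr t .
\]

Insert this into \eqref{eq:fan} and integrate first in $\beta$. For fixed $t$, the map $\beta\mapsto\eta$ is a bijection from $(0,\infty)$ onto $(0,1)$, with
\[
w=\frac1{1-\eta},\qquad\dr\beta=\frac{\er^{-2t}\,\dr\eta}{(1-\eta)^2}.
\]
Hence $w^{-a-2}\,\dr\beta=\er^{-2t}(1-\eta)^a\,\dr\eta$, and the result follows from \eqref{eq:Ka}.
\end{proof}

\subsection{The gain in dimension five}
For $n=5$ the bound \eqref{eq:Psitrivial} is too crude. We need the following refinement, in which the coefficient $\frac{21}{16}$ is exactly the one produced by \eqref{eq:lat2}.

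\begin{lemma}\label{lem:gain}
For all $u\ge0$,
\[
\Psi_1(u)+\frac{21}{16}\,\Psi_0(u)\le u^{\frac72}.
\]
\end{lemma}

\begin{proof}
For $u,p\ge0$,
\[
(u-p)_+^{\frac52}=\frac52\int_p^\infty(u-v)_+^{\frac32}\,\dr v,\qquad
u^{\frac72}-(u-p)_+^{\frac72}=\frac{35}4\int_0^\infty(u-v)_+^{\frac32}\min\{v,p\}\,\dr v .
\]
Therefore
\[
\Psi_0(u)=\frac52\int_0^\infty(u-v)_+^{\frac32}\,B(v)\,\dr v,\qquad
u^{\frac72}-\Psi_1(u)=\frac{35}4\int_0^\infty(u-v)_+^{\frac32}\,A(v)\,\dr v,
\]
where
\[
A(v):=2\int_0^1(1-\eta)\min\{v,p(\eta)\}\,\dr\eta,\qquad B(v):=\bigl|\{\eta\in[0,1]:p(\eta)<v\}\bigr| .
\]
Since $\frac{21}{16}\cdot\frac52=\frac{35}4\cdot\frac38$, it suffices to show that
\begin{equation}\label{eq:AB}
A(v)\ge\frac38\,B(v)\qquad\text{for all }v>0 .
\end{equation}
We use the three expressions for $p$ in \eqref{eq:p} and the identity $2\int_0^1(1-\eta)\,p(\eta)\,\dr\eta=\frac38$.

\textbf{Case 1:} $0<v\le\frac14$. We have $p\ge\frac14$ on $[0,\frac45]$, and $p(\eta)\ge\frac54(1-\eta)$ on $[\frac45,1]$. Hence $A(v)\ge\frac{24}{25}v$ and $B(v)\le\frac45v$.

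\textbf{Case 2:} $\frac14<v<\frac9{20}$. Write $v=\frac9{20}-\frac54\delta^2$ with $0<\delta<\frac25$. Then $\{p\ge v\}=[\frac25-\delta,\frac25+\delta]$, so $B(v)=1-2\delta$ and
\[
A(v)=\frac38-2\int_{-\delta}^{\delta}\left(\frac35-\theta\right)\frac54\left(\delta^2-\theta^2\right)\dr\theta=\frac38-2\delta^3 .
\]
Now \eqref{eq:AB} follows from $\delta^2<\frac4{25}<\frac38$.

\textbf{Case 3:} $v\ge\frac9{20}$. Here $A(v)=\frac38$ and $B(v)=1$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:Hardy}]
By the reductions of \S\ref{sec:reduction}, Lemma \ref{lem:convex} and \eqref{eq:Weylterm}, it suffices to prove that
\[
\bS_n(F,c_n)\le\mathcal W .
\]
Let $a=\frac{n-3}2$. We distinguish three cases.

\textbf{Case 1:} $n=4$ or $n\ge6$. Here $c_n=b_n$ and $a\ge\frac12$. By \eqref{eq:lat1}, Lemma \ref{lem:horizontal} and \eqref{eq:WviaU},
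\[
\bS_n(F,c_n)\le\frac1{(n-2)!}\int_0^\infty F(s)\,s^a\,\dr s\le\mathcal W .
\]

\textbf{Case 2:} $n=2$ or $n=3$. Here $c_n=b_n-\frac14$, $a\ge-\frac12$ and $(n-2)!=1$. We apply \eqref{eq:lat1} to the function $F(\cdot+\frac14)$, and then use Lemma \ref{lem:fan}, \eqref{eq:Psitrivial} and \eqref{eq:WviaU}:
\begin{equation}\label{eq:lowdim}
\bS_n(F,c_n)\le\int_{1/4}^\infty F(s)\left(s-\tfrac14\right)^a\dr s\le\mathcal W .
\end{equation}

\textbf{Case 3:} $n=5$. Here $c_5=0$. In \eqref{eq:lat2} write $s+\frac18=(s-\frac14)+\frac38$, and apply Lemma \ref{lem:fan} with the exponents $1$ and $0$. Since $K_0=\frac72K_1$, we obtain
\[
\bS_5(F,0)\le\frac{K_1}6\int_\R\Tr\left(\Psi_1(U)+\frac{21}{16}\,\Psi_0(U)\right)\er^{-2t}\,\dr t .
\]
Lemma \ref{lem:gain}, applied to the eigenvalues of $U(t)$, bounds the right-hand side by
\[
\frac{K_1}6\int_\R\Tr U^{\frac72}\,\er^{-2t}\,\dr t,
\]
which equals $\mathcal W$ by \eqref{eq:WviaU}.

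This proves Theorem \ref{thm:Hardy}, and Case 3 is Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
By \eqref{eq:lat3} and the second inequality in \eqref{eq:lowdim}, we have $\bS_n^\perp(F)\le\mathcal W$. It remains to apply Lemma \ref{lem:convex} and \eqref{eq:Weylterm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kinetic}]
Let $V:=\alpha\,\overline\rho^{\,2/d}$ with $\alpha:=4\pi^2\omega_d^{-2/d}$. This potential is $5$-radial, and it belongs to $L^{1+d/2}$ by the Sobolev and Jensen inequalities. Also, $\int V\rho=\int V\overline\rho$. By \eqref{eq:KyFan} and Theorem \ref{thm:main},
\[
\sum_j\int_{\R^d}|\nabla u_j|^2\,\dr x\ge\left(\alpha-\Lcl_{1,d}\,\alpha^{1+\frac d2}\right)\int_{\R^d}\overline\rho^{\,1+\frac2d}\,\dr x .
\]
Since $\Lcl_{1,d}=\frac2{d+2}\,\omega_d\,(2\pi)^{-d}$, the bracket equals $\frac d{d+2}\alpha$.
\end{proof}

\begin{remark}
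The following count indicates why the method stops at $n=5$. The lattice bound shifts the squared angular momentum by $b_n$, which equals $-\frac14$, $-\frac14$ and $-\frac1{12}$ for $n=3,4,5$. The Liouville transformation creates the potential $\eta-\frac54\eta^2$. Its mean with respect to the weight $(a+1)(1-\eta)^a$, $a=\frac{n-3}2$, equals $\frac1{12}$, $\frac4{35}$ and $\frac18$, respectively. Only for $n=5$ does the gain exceed the loss.
\end{remark}

\section{Asymptotic optimality of the inverse-square term}\label{sec:sharp}

We finish by testing \eqref{eq:Hardy} on the harmonic oscillator.

\begin{proposition}\label{prop:sharp}
Let $n\ge3$ and $0\le c<\frac{(n-2)^2}4$. Suppose that
\[
\Tr\left(-\Delta-\frac c{|x|^2}-V\right)_-\le\Lcl_{1,n}\int_{\R^n}V^{1+\frac n2}\,\dr x
\]
for all non-negative radial $V\in L^{1+n/2}(\R^n)$. Then $c\le\frac{(n-1)(n-2)}{12}$.
\end{proposition}

\begin{proof}
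Take $V=\left(E-\frac14|x|^2\right)_+$ with $E=J+\frac{n+1}2$ and $J\in\mathbb N$. The right-hand side then equals $\frac{E^{n+1}}{(n+1)!}$.

The eigenvalues of $-\Delta-c|x|^{-2}+\frac14|x|^2$ are
\[
2k+1+\sqrt{\nu_\ell^2-c}\le2k+\ell+\frac n2-\frac c{2\nu_\ell},\qquad k,\ell\ge0,
\]
with multiplicities $m_\ell$. The pairs with $2k+\ell=j$ have total multiplicity $\binom{j+n-1}{n-1}$. Since $V\ge E-\frac14|x|^2$, keeping only the pairs with $2k+\ell\le J$ gives
\[
\Tr\left(-\Delta-\frac c{|x|^2}-V\right)_-\ge\sum_{j=0}^J\binom{j+n-1}{n-1}\left(J-j+\frac12\right)
+c\sum_{\ell=0}^J\frac{m_\ell}{2\nu_\ell}\left(\left\lfloor\frac{J-\ell}2\right\rfloor+1\right).
\]
As $J\to\infty$, the first sum equals
\[
\binom{J+n}{n+1}+\frac12\binom{J+n}{n}=\frac{E}{(n+1)!}\prod_{i=1}^n\left(E+i-\frac{n+1}2\right)
=\frac{E^{n+1}}{(n+1)!}-\frac{n-1}{24}\,\frac{E^{n-1}}{(n-1)!}+O\left(E^{n-3}\right).
\]
Since $m_\ell\sim\frac{2\ell^{n-2}}{(n-2)!}$, the second sum is asymptotic to
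\[
\frac1{2\,(n-2)!}\int_0^E\nu^{n-3}(E-\nu)\,\dr\nu=\frac1{2(n-2)}\,\frac{E^{n-1}}{(n-1)!}.
\]
Comparing the terms of order $E^{n-1}$, we obtain $\frac c{2(n-2)}\le\frac{n-1}{24}$.
\end{proof}

Together with Theorem \ref{thm:Hardy}, this shows that for $n\ge6$ the largest coupling which is compatible with the semiclassical constant for radial potentials lies between $\frac{n^2-7n+9}{12}$ and $\frac{n^2-3n+2}{12}$. Its ratio to the Hardy constant therefore tends to $\frac13$.

\end{document}
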